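\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}

\newcommand{\E}{\mathrm{E}}
\newcommand{\pr}{\mathrm{P}}
\newcommand{\hP}{\widehat{\mathrm{P}}}
\newcommand{\mbX}{\mathbb{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Minimax Estimation of Treatment Harm Bounds\\ via Multiscale Partitioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A randomized trial with binary outcomes identifies the treatment harm rate (THR) only up to a pair of sharp bounds. We determine how accurately these bounds can be learned. With $d$ covariates, H\"older smoothness $s$, margin exponent $\gamma$ and the strong density condition, the minimax rate is
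\[
n^{-1/2}+\big\{(\log n/n)^{s/(2s+d)}/\log n\big\}^{1+\gamma}
\]
for all $s>0$ and $\gamma\ge0$. Whenever this rate is slower than $n^{-1/2}$, bounds based on a learned partition with few cells, a learned classifier or learned dual variables miss it by a power of $\log n$. We also construct a confidence interval for the THR that is valid in finite samples under randomization alone. It attains the rate without knowledge of $s$ or $\gamma$, over a range that includes all $(s,\gamma)$ with $2s\gamma\ne d$ when $d\le16$. The same method gives the minimax rate for the $L_1$ norm of a H\"older function in white noise, closing a gap left by Lepski, Nemirovski and Spokoiny (1999).
\end{abstract}

\section{Introduction}

A treatment that helps on average may still harm some patients. For binary outcomes, the proportion harmed is called the treatment harm rate (THR). It depends on the joint law of the two potential outcomes, so even a randomized controlled trial (RCT) only places it in an interval $[L,U]$. The sharp bounds were given by \citet{gadbury} without covariates, and by \citet{zhang} and \citet{kallus} with covariates.

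\citet{liangwu} showed that a partition of the covariate space into four cells attains $[L,U]$. They learn a partition from one part of the data and estimate its bounds from another. The sharpness lost is at most a multiple of the $L_1$ error of the fitted outcome regressions, and their confidence intervals rest on normal approximations. \citet{kallus} evaluates a learned sign rule on held-out data and controls its bias through a margin condition. \citet{jls} learn dual variables for a transport problem and obtain asymptotically valid bounds for a wide class of estimands. All three approaches remain conservative when the fitted model is wrong. They leave two questions. \textbf{First, how close to the sharp bounds can any procedure come with $n$ observations? Second, can this accuracy be reached by an interval whose coverage relies on randomization only?}

We answer the first question, including the exact power of $\log n$, for the smoothness and margin classes of \citet{at}. If the margin exponent $\gamma$ satisfies $2s\gamma<d$, the approaches above lose at least $n^{-s(1+\gamma)/(2s+d)}$ in the worst case, whichever learner they use. The minimax rate is smaller by the factor $(\log n)^{(1+\gamma)(s+d)/(2s+d)}$. We answer the second question positively over most of the parameter range, with a single interval that adapts to $s$ and $\gamma$.

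The underlying task is to estimate the $L_1$ norm of a regression function. For H\"older balls in one-dimensional white noise, \citet{lns} obtained the upper bound $(n\log n)^{-s/(2s+1)}$ and a lower bound smaller by a power of $\log n$. \citet{hjm} proved that this upper bound is sharp over the larger Besov balls $B^s_{p,\infty}$ with $p<\infty$. They noted that the H\"older case remained open, and expected the same rate there. We show that the H\"older rate is strictly faster.

Several of our tools come from this literature. Trigonometric approximation with unbiased estimation, and priors with matching moments, are due to \citet{lns}. Treating small and large values separately follows \citet{cailow} and \citet{hjm}, and the use of Poisson sampling follows \citet{jiao} and \citet{wuyang}. We add two devices. One is a truncation that gives finer spatial scales lower polynomial degree. The other is a penalty that turns the approximation into a lower bound under every distribution.

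Section \ref{sec:rates} states the results. Section \ref{sec:partition} builds a fine partition and a smooth lower bound on each cell, and section \ref{sec:estimation} estimates that bound without bias. The confidence interval is defined in section \ref{sec:ci}, and section \ref{sec:remarks} discusses limitations. All proofs are in the Appendix.

\section{Minimax Rates for the Sharp Bounds}
\label{sec:rates}

Let $(Y_i(0),Y_i(1),X_i)$, $i\le n$, be i.i.d., with outcomes in $\{-1,1\}$ and covariates in $[0,1)^d$. The assignment vector $(A_1,\dots,A_n)\in\{0,1\}^n$ is independent of these variables, and we observe $(X_i,A_i,Y_i)$ with $Y_i=Y_i(A_i)$. We condition on the assignments and write $n_0,n_1$ for the arm sizes. The THR is $\theta=\pr(Y(0)=1,Y(1)=-1)$. Let $\mu_0(x)$ and $\mu_1(x)$ be the conditional probabilities of $Y(0)=1$ and $Y(1)=1$, and put
\[
\eta_L=\mu_0-\mu_1,\qquad \eta_U=\mu_0+\mu_1-1 .
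\]
The sharp bounds $L=\E(\mu_0-\mu_1)_+$ and $U=\E\min\{\mu_0,1-\mu_1\}$ can be written as
\begin{equation}\label{eq:LU}
L=\tfrac12\big(\E\eta_L+\E|\eta_L|\big),\qquad U=\tfrac12\big(1+\E\eta_L-\E|\eta_U|\big).
\end{equation}

Let $K(x,r)$ be the closed cube with center $x$ and side $2r$, and let $|K|$ denote the Lebesgue measure of a set $K$. For $s>0$, $\gamma\ge0$ and $C_0\ge1$, we use the following conditions on $X$ and a function $\eta$.
\begin{enumerate}
\item[C1.] $X$ has a density lying in $[1/C_0,C_0]$ on its support $\mbX$, and $|\mbX\cap K(x,r)|\ge r^d/C_0$ for all $x\in\mbX$ and $0<r\le1$.
\item[C2.] $\eta$ extends to $\mathbb R^d$ with all derivatives of order $0,\dots,\lceil s\rceil-1$ bounded by $C_0$. Those of the highest order are H\"older with exponent $s+1-\lceil s\rceil$ and constant $C_0$.
\item[C3.] $\pr(0<|\eta(X)|\le t)\le C_0t^\gamma$ for all $t>0$.
\end{enumerate}
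Condition C3 is vacuous for $\gamma=0$, and it allows $\eta$ to vanish on a set of positive probability. Neither the density nor its support is known. Let $\cP_L$ and $\cP_U$ be the classes of laws satisfying C1--C3 with $\eta=\eta_L$ and $\eta=\eta_U$, respectively. Define
\[
\delta_n=\frac{1}{\log n}\Big(\frac{\log n}{n}\Big)^{s/(2s+d)},\qquad \rho_n=n^{-1/2}+\delta_n^{1+\gamma}.
\]
The second term of $\rho_n$ dominates exactly when $2s\gamma<d$.

Fix $\alpha\in(0,1)$. Statements about rates are for large $n$ and assume $\min(n_0,n_1)\ge\pi_0n$ for a fixed $\pi_0>0$. Their constants may depend on $(s,\gamma,d,C_0,\pi_0,\alpha)$. In lower bounds over $\cP_L$ and $\cP_U$, we assume that $C_0$ exceeds a constant depending on $(s,\gamma,d)$.

\begin{theorem}\label{thm:minimax}
For all $s>0$, $\gamma\ge0$ and $d\ge1$,
\[
\inf_{\widetilde L}\sup_{\cP_L}\E|\widetilde L-L|\asymp\rho_n,\qquad
\inf_{\widetilde U}\sup_{\cP_U}\E|\widetilde U-U|\asymp\rho_n .
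\]
Among confidence limits with $\inf_{\cP_L}\pr(\widetilde L\le L)\ge1-\alpha$, the least value of $\sup_{\cP_L}\E(L-\widetilde L)_+$ is also of order $\rho_n$, and likewise for upper limits for $U$. If $\gamma=0$, these statements also hold when $X$ is known to be uniform.
\end{theorem}

Both $\theta=L$ and $\theta=U$ are compatible with any observed law. The lower bounds therefore apply to the endpoints of every confidence interval for $\theta$. The next result removes C1--C3 from the coverage guarantee. Fix an enumerated set $\cS=\{s_1,s_2,\dots\}\subset(0,\infty)$ that contains the positive rationals.

\begin{theorem}\label{thm:ci}
The interval $[\widehat L,\widehat U]$ of section \ref{sec:ci}, which does not use $s$, $\gamma$ or $C_0$, has the following properties.
\begin{enumerate}
\item[(i)] For every $n$ and every law of $(Y(0),Y(1),X)$,
\[
\pr(\widehat L\le L\le\theta\le U\le\widehat U)\ge1-\alpha .
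\]
\item[(ii)] We have $\sup_{\cP_L}\E|\widehat L-L|+\sup_{\cP_U}\E|\widehat U-U|=O(\rho_n)$ in each of these cases: (a) $2s\gamma<d$ and $(s-1)\gamma\le2s$; (b) $2s\gamma>d$; (c) $2s\gamma=d$ and $s\in\cS$.
\end{enumerate}
\end{theorem}

\begin{remark}
The second condition in (a) holds whenever $s\le1$ or $\gamma\le2$. It also follows from the first when $d\le16$, because $4(s-1)\le s^2$.
\end{remark}

For a partition $\Delta$, the lower bound of \citet{liangwu} is $L(\theta,\Delta)=\sum_{B\in\Delta}(\E[\eta_L1_B])_+$. Such bounds cannot approach $L$ at the rate $\rho_n$, even if the number of cells grows as a power of $n$.

\begin{proposition}\label{prop:partition}
Let $2s\gamma<d$. There is $c>0$ such that every data-dependent partition $\Delta$ with at most $cn^{(d-s\gamma)/(2s+d)}$ cells satisfies
\[
\sup_{\cP_L}\E\{L-L(\theta,\Delta)\}\ge c\,n^{-s(1+\gamma)/(2s+d)} .
\]
The same holds if $L(\theta,\Delta)$ is replaced by $\int\chi\eta_L\,d\pr$ for a learned $[0,1]$-valued function $\chi$, or by the population value of a learned dual bound of \citet{jls}.
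\end{proposition}

Our last result concerns the white noise model $dY(x)=\eta(x)\,dx+n^{-1/2}dW(x)$ on $[0,1]^d$.

\begin{theorem}\label{thm:wn}
For every $s>0$ and $C_0>0$, the minimax risk $\inf_{\widetilde F}\sup_\eta\E\big|\widetilde F-\|\eta\|_1\big|$ over the H\"older ball C2 is of order $\delta_n$.
\end{theorem}

This rate equals $(n\log n)^{-s/(2s+d)}(\log n)^{-d/(2s+d)}$.

\section{Multiscale Partitioning}
\label{sec:partition}

\subsection{Sample Splitting}

Put $m=\lfloor\min(n_0,n_1)/6\rfloor$. For each $i\le6m$, choose an arm by a fair coin and take its $i$-th unit. The selected units are i.i.d. The sign $Z=(1-2A)Y$ has regression function $\eta_L$, and $Z=Y$ has regression function $\eta_U$. By \eqref{eq:LU}, it suffices to study
\[
F=\E|\eta(X)|,\qquad \eta(x)=\E(Z\mid X=x),\qquad Z\in\{-1,1\}.
\]

We split the selected units into blocks of sizes $m,m,2m,2m$. The first two blocks are $\cD_0$ and $\cD_1$. From the last two we take samples $\cD_2$ and $\cD_3$ with independent Poisson$(m)$ sizes. If $m<4$ or a size exceeds $2m$, we report $[0,1]$. This cannot reduce coverage, and a size exceeds $2m$ with probability at most $2e^{-m/3}$. We may therefore treat $\cD_2$ and $\cD_3$ as independent Poisson processes with intensity $m\pr$.

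Below, $\pr\phi$ is the mean of $\phi$ at a new observation and $\hP\phi$ is its average over $\cD_1$. We write $\E_*$ and $\var_*$ for moments given $\cD_0$ and $\cD_1$.

\subsection{A Fine Partition}

Let $M=\lceil\log_2m\rceil$ and $\Lambda=\log(9M^5m^2/\alpha)$, so that $M\le\Lambda$. A \emph{tuning vector} consists of $k,N\in\{1,\dots,M\}$ and $h,u,w\in\{2^{-1},\dots,2^{-M}\}$ such that
\begin{equation}\label{eq:adm}
mh^d\min(w^2,b^{-J})\ge100k\Lambda,\qquad\text{where } b=2^{kd},\quad J=\lceil\log_2N\rceil .
\end{equation}
There are at most $M^5$ tuning vectors. Fix one of them.

For $0\le j\le J$, divide $[0,1)^d$ into half-open cubes of side $2^{-kj}h$, called cubes of level $j$. For a cube $R$, let $R^*$ be the concentric half-open cube with three times the side. For each cube $Q$ of level $0$, fit a polynomial of degree at most $k$ by least squares to the points of $\cD_0$ in $Q^*$. Let $g_Q$ be this fit if its supremum norm on $Q^*$ lies in $(u,2]$, and let $g_Q=0$ otherwise. Put $g=g_Q$ on $Q$.

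Where $|g|$ is large we use its sign. The remaining region is cut into \emph{cells}, which are the nonempty sets
\[
B=\{x\in R_J:\ t\le g(x)<t+w/N\},\qquad t\in\{-w,-w+w/N,\dots,w-w/N\},
\]
with $R_J$ of level $J$. Each cell determines a chain $Q=R_0\supset\dots\supset R_J$, and each $Q$ contains at most $2Nb^J$ cells. Suppressing $B$ in the notation for its chain, define
\[
\phi_j(x,z)=\frac{\{z-g_Q(x)\}1\{x\in R_j^*\}}{\hP(R_j^*)},\qquad p_B=\hP(B)+\frac{2\Lambda}{m}.
\]
We \emph{retain} $B$ if, for all $0\le j\le J$,
\begin{equation}\label{eq:gate}
\hP(R_j^*)\ge \frac{h^d}{kb^{j}},\quad |\hP\phi_j|\le b^jw,\quad p_B\le kh^d,\quad |\hP(Z1_B)|\le w\sqrt{kh^dp_B}.
\end{equation}
Let $G$ be the union of the retained cells. The unknown parameters of a retained cell are
\[
y_B=\pr(Z1_B),\qquad a_j=\pr\phi_j,\qquad r_j=a_j-a_{j-1}\quad(j\ge1).
\]
As in \citet{liangwu}, the bound $|y_B|\le\int_B|\eta|\,d\pr$ needs no model. Our cells are too small for $|y_B|$ to be estimated by substitution, so we replace it by a smooth lower bound.

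\subsection{A Smooth Lower Bound}

Let $S$ be the periodic convolution of $\sgn(\sin x)$ with the Jackson kernel, that is, the probability density on $[-\pi,\pi]$ proportional to $\{\sin(N'x/2)/\sin(x/2)\}^{2k}$, where $N'=\lceil N/k\rceil$. The normalizing integral is at least a multiple of $N^{2k-1}$, so the kernel has mass at most $C_k(Nx)^{1-2k}$ outside $[-x,x]$. Hence $S(x)=\sum_{|\nu|\le N}c_\nu e^{i\nu x}$ satisfies
\begin{equation}\label{eq:S}
|S|\le1 \text{ on }\mathbb R,\qquad |S(x)-\sgn x|\le 2C_k(N|x|)^{1-2k}\quad(0<|x|\le\pi/2).
\end{equation}
Parseval's identity gives $\sum_\nu|c_\nu|\le\sqrt{2N+1}\le e^N$.

For an entire function $H(\zeta)=\sum_lH_l\zeta^l$, write $[H]_D=\sum_{l\le D}H_l$. For a retained cell, define
\begin{gather*}
f_B(\zeta)=t+a_0+\sum_{j=1}^J\zeta^jr_j,\qquad q_B=(1-e^{-N})\,[S(f_B(\cdot)/w)]_{5N},\\
\varepsilon_B=e^{6N}\sum_{j=1}^J(4^jr_j/w)^{l_j},\qquad l_j=2\lceil6N/j\rceil .
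\end{gather*}
When $\eta$ is smooth, $f_B(1)=t+a_J$ approximates $\eta$ on $B$, and $q_B$ approximates its sign. Because $r_j$ is multiplied by $\zeta^j$, it enters $q_B$ with degree at most $5N/j$. Fine scales are noisy, and these lower degrees keep the variance of order $e^{O(N)}$. H\"older continuity makes every $r_j$ geometrically small, so the truncation costs little.

\begin{proposition}\label{prop:minorant}
For all real values of $y_B,a_0,\dots,a_J$,
\begin{equation}\label{eq:minorant}
y_Bq_B-e^{-N}\frac{y_B^2}{wp_B}-e^Nwp_B\,\varepsilon_B\le|y_B| .
\end{equation}
If $|r_j|\le4^{-j}w$ for all $j$, then $|q_B|\le1$ and $|q_B-S(f_B(1)/w)|\le2e^{-N}$.
\end{proposition}

\section{Unbiased Estimation}
\label{sec:estimation}

For a bounded complex function $\psi$, put $v(\psi)=\pr|\psi|^2/m$. The exponential formula for a Poisson process $\cD$ with intensity $m\pr$ gives
\begin{equation}\label{eq:poisson}
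\E\prod_{O\in\cD}\Big(1+\frac{\psi(O)}m\Big)=e^{\pr\psi},\qquad
\E\Big|\prod_{O\in\cD}\Big(1+\frac{\psi(O)}m\Big)\Big|^2=e^{2\operatorname{Re}\pr\psi+v(\psi)}.
\end{equation}
Let $\mathsf U_l(\psi)=m^{-l}\sum\psi(O_1)\cdots\psi(O_l)$, where the sum is over ordered $l$-tuples of distinct units of $\cD_2$. It is unbiased for $(\pr\psi)^l$. With $\psi_\zeta=\phi_0+\sum_{j=1}^J\zeta^j(\phi_j-\phi_{j-1})$, set
\begin{gather*}
\hat q_B=(1-e^{-N})\Big[\sum_{|\nu|\le N}c_\nu e^{i\nu t/w}\prod_{O\in\cD_2}\Big(1+\frac{i\nu\psi_\zeta(O)}{mw}\Big)\Big]_{5N},\\
\hat\varepsilon_B=e^{6N}\sum_{j=1}^J\mathsf U_{l_j}\big(4^j(\phi_j-\phi_{j-1})/w\big),\qquad
\hat y_B=\frac1m\sum_{\cD_3}Z1_B(X).
\end{gather*}
The statistic $\hat q_B$ is real because $c_{-\nu}=\bar c_\nu$. From now on, sums over $B$ run over retained cells. Our two estimators of $F$ are
\begin{align*}
T^\circ&=\frac1m\sum_{\cD_3}Z\sgn\{g(X)\}1\{X\notin G\}+\sum_B\hat y_B\hat q_B,\\
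T&=T^\circ-\sum_B\Big\{e^{-N}\frac{\mathsf U_2(Z1_B)}{wp_B}+e^Nwp_B\,\hat\varepsilon_B\Big\}.
\end{align*}
Put $V=w^2h^d(80b)^{36N}$. By \eqref{eq:adm}, $V\ge1/m$.

\begin{proposition}\label{prop:variance}
For every law of $(X,Z)$ there is an event $\cE$, determined by $\cD_0$ and $\cD_1$, with $\pr(\cE^c)\le\alpha/(9m)$, on which every tuning vector satisfies
\[
\E_*T\le F,\qquad \var_*T\le V,\qquad\var_*T^\circ\le V .
\]
\end{proposition}

The variance bound is known to the analyst and involves no model. Smoothness is needed only to control the bias.

\begin{proposition}\label{prop:bias}
Let $2s\gamma<d$ and $\epsilon>0$. For large $m$ there is a tuning vector with $V\le m^{-1+\epsilon}$ such that, uniformly under C1--C3, with probability $1-O(1/m)$,
\[
|F-\E_*T^\circ|\le C\delta_m^{1+\gamma}.
\]
If $(s-1)\gamma\le2s$, the same bound holds for $T$.
\end{proposition}

\section{Confidence Intervals}
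\label{sec:ci}

When $2s\gamma\ge d$, an ordinary learned partition is accurate enough. Let $\chi_i$ be the $\{-1,1\}$-valued local polynomial plug-in classifier of \citet{at}, trained on $\cD_0$ for smoothness $s_i$. Put $T_i=\hP(Z\chi_i)$. Given $\cD_0$, this statistic has mean at most $F$ and variance at most $1/m$. If C1--C3 hold with smoothness $s_i$, Theorem 3.3 of \citet{at} bounds the expected excess misclassification risk of $\chi_i$, which equals $(F-\E T_i)/2$, and gives
\begin{equation}\label{eq:at}
F-\E T_i\le Cm^{-s_i(1+\gamma)/(2s_i+d)} .
\end{equation}

Let $\underline F$ be the largest of the numbers
\[
T-\frac{9M^5}{\alpha}V\sqrt m\quad\text{(all tuning vectors)},\qquad T_i-\frac{18i^2}{\alpha\sqrt m}\quad(i\le m),
\]
clipped to $[0,1]$. Write $\underline F_L$ and $\underline F_U$ for its values under the two choices of $Z$. Let $\bar Z$ be the average of $(1-2A)Y$ over $\cD_1$, and let $z_m=\sqrt{3/(\alpha m)}$. The interval in Theorem \ref{thm:ci} has endpoints
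\[
\widehat L=\tfrac12(\bar Z-z_m+\underline F_L),\qquad \widehat U=\tfrac12(1+\bar Z+z_m-\underline F_U),
\]
each clipped to $[0,1]$.

\begin{remark}
Any other classifier trained on $\cD_0$, such as those used by \citet{liangwu}, can be inserted in the list $\chi_1,\chi_2,\dots$ without affecting Theorem \ref{thm:ci}. For part (i), arbitrary covariates may first be mapped into $[0,1)^d$ by a fixed function, since coarsening the covariates can only widen $[L,U]$.
\end{remark}

\section{Concluding Remarks}
\label{sec:remarks}

Theorem \ref{thm:minimax} gives the minimax rate for every $(s,\gamma,d)$. It shows that evaluating a learned partition is rate optimal exactly when $2s\gamma\ge d$. Otherwise it can be improved by a power of $\log n$, and by no more.

Theorem \ref{thm:ci}(ii) is less complete. When $2s/(s-1)<\gamma<d/(2s)$ with $s>1$, which requires $d\ge17$, we attain $\rho_n$ only with coverage over the class $\cP_L$ or $\cP_U$. We do not know whether coverage under all laws has a cost there. By \eqref{eq:at}, any such cost is at most logarithmic for $s\in\cS$. On the line $2s\gamma=d$, we prove adaptation only over the countable set $\cS$. Finally, the constants in our construction are large. The results describe attainable rates, and we make no claim of a gain at the size of a typical trial.

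\section*{Appendix}

\subsection*{A1. Proofs of the Upper Bounds}

\noindent{\bf Proof of Proposition \ref{prop:minorant}}

\begin{proof}
Let $H(\zeta)=S(f_B(\zeta)/w)$ and $\lambda=\max\{1,\max_j(4^j|r_j|/w)^{1/j}\}$. On the circle $|\zeta|=2/\lambda$ we have $|\operatorname{Im}f_B(\zeta)|\le w\sum_j2^{-j}\le w$, and so $|H(\zeta)|\le e^{2N}$. Cauchy's inequality gives $|H_l|\le e^{2N}(\lambda/2)^l$.

If $\lambda=1$, then $|[H]_{5N}-H(1)|\le e^{2N}2^{-5N}\le e^{-N}$. Since $|H(1)|\le1$, the second assertion follows. If $\lambda>1$, then $|q_B|\le2e^{2N}\lambda^{5N}$. Moreover $\varepsilon_B\ge e^{6N}\lambda^{12N}$, because each $l_j$ is even and $jl_j\ge12N$.

In both cases $|q_B|\le1+\sqrt{\varepsilon_B}$. Thus $y_Bq_B\le|y_B|+|y_B|\sqrt{\varepsilon_B}$, and \eqref{eq:minorant} follows from the inequality of arithmetic and geometric means.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:variance}}

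\begin{proof}
\emph{Step 1: consequences of retention.} Condition on $\cD_0$. If $|\psi|\le1_K$, Bernstein's inequality gives
\begin{equation}\label{eq:bern}
|\hP\psi-\pr\psi|\le\sqrt{2\pr(K)\Lambda/m}+\Lambda/(3m)
\end{equation}
with probability at least $1-2e^{-\Lambda}$. Let $\cE$ be the event that this holds for $1_{R^*}$ and $(Z-g_Q)1_{R^*}/3$ with $K=R^*$, and for $1_B$ and $Z1_B$ with $K=B$, for all cubes, cells and tuning vectors. By \eqref{eq:adm}, each tuning vector contributes at most $8Nb^Jh^{-d}\le m/2$ functions. Hence $\pr(\cE^c)\le M^5me^{-\Lambda}=\alpha/(9m)$.

Work on $\cE$. The first condition in \eqref{eq:gate} implies $m\hP(R_j^*)\ge100\Lambda$. Under that condition, \eqref{eq:bern} and \eqref{eq:adm} give
\begin{equation}\label{eq:cube}
\frac12\le\frac{\pr(R_j^*)}{\hP(R_j^*)}\le2,\qquad |\hP\phi_j-a_j|\le0.7\,b^{j/2}w,\qquad v(\phi_j)\le\frac{b^jw^2}{\Lambda}.
\end{equation}
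For every cell they also give
\begin{equation}\label{eq:cell}
\pr(B)\le2p_B,\qquad p_B\le2\pr(B)+3\Lambda/m,\qquad|\hP(Z1_B)-y_B|\le0.3\,w\sqrt{h^dp_B}.
\end{equation}
A retained cell therefore satisfies
\begin{equation}\label{eq:cert}
|r_j|\le3b^jw,\qquad v(\phi_j-\phi_{j-1})\le\frac{4b^jw^2}{\Lambda},\qquad |y_B|+\sqrt{2v(Z1_B)}\le2w\sqrt{kh^dp_B}.
\end{equation}

\emph{Step 2: one cell.} Let $\|\cdot\|$ be the $L_2$ norm under $\E_*$. On the circle $|\zeta|=1/(4b)$, \eqref{eq:cube} and \eqref{eq:cert} give $|\operatorname{Im}\pr\psi_\zeta|\le w$ and $v(\psi_\zeta)\le4w^2/\Lambda$. By \eqref{eq:poisson}, each product in $\hat q_B$ has squared norm at most $e^{2N+4N^2/\Lambda}\le e^{6N}$. Cauchy's formula on this circle, with Fubini's theorem and Minkowski's inequality, yields
\begin{equation}\label{eq:qhat}
\E_*\hat q_B=q_B,\qquad\|\hat q_B\|\le e^{4N}\sum_{l\le5N}(4b)^l\le(11b)^{5N}.
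\end{equation}

For real $\psi$ with $r=\pr\psi$ and $v=v(\psi)$, we have $\sum_l\mathsf U_l(\psi)x^l/l!=\prod(1+x\psi/m)$. The product of these generating functions at $x$ and $x'$ has mean $e^{(x+x')r+xx'v}$. Comparing coefficients gives $\E_*\mathsf U_l(\psi)=r^l$ and
\[
\|\mathsf U_l(\psi)\|^2=\sum_{i=0}^l\binom li^2i!\,v^ir^{2(l-i)}\le\big(|r|+\sqrt{lv}\big)^{2l}.
\]
Now use \eqref{eq:cert}, $jl_j\le14N\le14\Lambda$ and $p_B\le kh^d$. We obtain
\[
e^N\|\hat\varepsilon_B\|\le e^{7N}J(44b)^{14N}\le(80b)^{14N},\quad \|\hat y_B\|\le2kwh^d,\quad\frac{\|\mathsf U_2(Z1_B)\|}{wp_B}\le4kwh^d .
\]
Given $\cD_0$ and $\cD_1$, the factors $\hat y_B$ and $\hat q_B$ are independent. Hence the contribution of $B$ to $T$, or to $T^\circ$, has norm at most $2kwh^d(80b)^{14N}$. The mean of its contribution to $T$ is the left side of \eqref{eq:minorant}.

\emph{Step 3: summation.} The first sum in $T^\circ$ has mean at most $\int_{G^c}|\eta|\,d\pr$ and variance at most $1/m$. With \eqref{eq:minorant}, this gives $\E_*T\le F$.

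The contribution of the cells in $Q$ depends only on the Poisson points in $Q^*$, and each $Q^*$ meets at most $5^d$ such cubes. Both standard deviations are therefore at most
\[
m^{-1/2}+(5/h)^{d/2}\cdot2Nb^J\cdot2kwh^d(80b)^{14N}\le wh^{d/2}(80b)^{18N}.
\]
Here we used $m^{-1/2}\le wh^{d/2}$, $5^{d/2}\le b^2$, $k\le b$ and $J\le N$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:bias}}

\begin{proof}
Put $s'=\min(s,1)$ and fix an integer $k\ge\max\{s,3/s',2+\gamma,10C_0^2\}$. Let $h$ be the largest dyadic number with $h^s\le\sigma$, where $\sigma=\sqrt{\Lambda/(mh^d)}$. Take dyadic $u\in[C_2\sigma,2C_2\sigma)$ and $w\in[C_3u,2C_3u)$, and let $N=\lfloor\kappa\log m\rfloor$. We choose $C_2$ large, then $C_3$ large, and then $\kappa>0$ small. Thus
\[
h^s\asymp\sigma\asymp u\asymp w\asymp(\log m/m)^{s/(2s+d)},\qquad \delta:=w/N\asymp\delta_m .
\]
Since $b^J\le(2N)^{kd}$, condition \eqref{eq:adm} holds for large $m$. Since $w^2h^d\asymp\Lambda/m$, we have $V\le m^{-1+\epsilon}$ for small $\kappa$. We work on $\cE$.

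We use the following fact twice. Uniformly over cubes $K$ and nonzero polynomials $p$ of degree at most $k$,
\begin{equation}\label{eq:sublevel}
\big|\{x\in K:|p(x)|\le\beta\textstyle\sup_K|p|\}\big|\big/|K|\to0\quad\text{as }\beta\to0 .
\end{equation}
After rescaling, this follows from compactness of the unit sphere of polynomials and the fact that their zero sets are null.

\emph{Step 1: the preliminary fit.} Call a cube $Q$ of level $0$ \emph{heavy} if $\pr(Q^*)\ge h^d/(2k)$. By C1 and \eqref{eq:cube}, $Q$ is heavy if it meets $\mbX$ or contains a retained cell. Let $\tau_Q$ be the Taylor polynomial of $\eta$ of degree $\lceil s\rceil-1$ at the center $x_Q$. Let $\mathbf v(x)$ be the vector of monomials of degree at most $k$ in $(x-x_Q)/h$, multiplied by $1_{Q^*}(x)$.

For heavy $Q$, \eqref{eq:sublevel} and the upper bound on the density show that the eigenvalues of $h^{-d}\pr(\mathbf v\mathbf v^\top)$ are bounded away from zero. By Bernstein's inequality, with probability $1-O(1/m)$ the averages over $\cD_0$ of $h^{-d}\mathbf v\mathbf v^\top$ and $h^{-d}\mathbf v(Z-\tau_Q)$ are within $O(\sigma)$ of their means for all $Q$. The latter mean is $O(h^s)$. On this event, the least squares fit is within $C_1\sigma$ of $\tau_Q$ on every heavy $Q^*$, for a constant $C_1$. In particular the fit is bounded by $2$, since $|\eta|\le1+o(1)$ on $Q^*$.

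If $C_2\ge C_1$, the polynomial $\tau_Q-g_Q$ is bounded by $2u$ on $Q^*$, whether or not the fit was replaced by zero. Its gradient is then $O(u/h)$. Together with C2, this shows that $\xi=\eta-g_Q$ satisfies
\[
|\xi(x)|\le Cu,\qquad|\xi(x)-\xi(x')|\le Cu(\|x-x'\|_\infty/h)^{s'}\qquad(x,x'\in Q^*),
\]
with $C$ independent of $C_3$. The oscillation of $\xi$ on $R_j^*$ is thus $O(8^{-j}u)$.

Now $a_j$ is the conditional mean of $\xi$ on $R_j^*$ times $\pr(R_j^*)/\hP(R_j^*)$. Under the first condition in \eqref{eq:gate}, this ratio is $1+O(\sigma b^{J/2})=1+o(8^{-J})$ by \eqref{eq:bern}. For large $C_3$ we get $|\xi|\le w/10$ on $Q^*$ and $|a_j-\xi|\le8^{-j}w/10$ on $R_j^*$. Consequently, for $x\in B$,
\begin{equation}\label{eq:smooth}
|a_j|\le w/5,\quad|r_j|\le8^{-j}w,\quad|f_B(1)|\le1.2w,\quad|f_B(1)-\eta(x)|\le2\delta,\quad|\eta(x)|\le2w .
\end{equation}

\emph{Step 2: cells that meet $\mbX$ are retained.} For such a cell, C1 gives $\pr(R_j^*)\ge h^db^{-j}/C_0^2$. The first condition in \eqref{eq:gate} then follows from \eqref{eq:bern}. The second follows from \eqref{eq:cube} and \eqref{eq:smooth}. The last two follow from \eqref{eq:cell}, since $\pr(B)\le C_0h^d$ and $|y_B|\le2w\pr(B)\le2w\sqrt{2C_0h^dp_B}$.

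\emph{Step 3: the bias of $T^\circ$.} By Step 2, almost surely on $G^c$ we have $|g|\ge w>|\xi|$, so $g$ and $\eta$ have the same sign. Hence
\[
F-\E_*T^\circ=\sum_B\int_B(|\eta|-\eta q_B)\,d\pr .
\]
If $x\in B$ and $|\eta(x)|\ge4\delta$, then $f_B(1)$ has the sign of $\eta(x)$ and at least half its size. By \eqref{eq:S}, \eqref{eq:smooth} and Proposition \ref{prop:minorant},
\[
0\le F-\E_*T^\circ\le C\,\E\big[|\eta|\min\{1,(\delta/|\eta|)^{2k-1}\}\big]+2e^{-N}\E\big[|\eta|1\{|\eta|\le2w\}\big].
\]
Split the first expectation over the ranges $0<|\eta|\le\delta$ and $2^i\delta<|\eta|\le2^{i+1}\delta$, $i\ge0$. By C3 it is $O(\delta^{1+\gamma})$, because $2k-1>1+\gamma$. The second term is $O(e^{-N}w^{1+\gamma})=O(\delta^{1+\gamma})$. This proves the first claim.

\emph{Step 4: the penalties.} It suffices to bound the mean of each penalty by $e^{-N}N^{C}w^{1+\gamma}$, which is $O(\delta^{1+\gamma})$. For the first, Cauchy--Schwarz, \eqref{eq:cell} and C3 give
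\[
\sum_B\frac{y_B^2}{wp_B}\le\frac2w\,\E\big[\eta^21\{|\eta|\le2w\}\big]\le Cw^{1+\gamma}.
\]
For the second, $4^j|r_j|/w\le2^{-j}$ and $2^{12}>e^8$ give
\begin{equation}\label{eq:pen}
e^Nwp_B\varepsilon_B\le e^{-N}p_B\sum_{j=1}^J8^j|r_j|\le e^{-N}Jwp_B .
\end{equation}

Call a heavy cube \emph{flat} if $g_Q=0$, and \emph{steep} otherwise. In a flat cube, $|\eta|\le w$ on $Q^*$ and $|a_j|\le kb^Jh^{-d}\int_{Q^*}|\eta|\,d\pr$. Each point lies in at most $3^d$ of the sets $Q^*$. By the first inequality in \eqref{eq:pen}, the flat cubes therefore contribute at most $e^{-N}N^C\E[|\eta|1\{|\eta|\le w\}]$, as required.

For the steep cubes, \eqref{eq:pen} and \eqref{eq:cell} reduce the claim to
\begin{equation}\label{eq:steep}
\sum_{B\text{ in steep cubes}}\{\pr(B)+\Lambda/m\}\le N^Cw^\gamma .
\end{equation}
For large $C_2$, a steep cube has $\sup_{Q^*}|\eta|\ge u/2$. Put $c_*=3^{-d}/(2k)$. For large $C_2$, every cube $K$ of side at most $4h$ satisfies
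\begin{equation}\label{eq:nonzero}
\pr(K)\ge c_*|K|\ \text{ and }\ \sup_K|\eta|\ge u/2\quad\Longrightarrow\quad\pr(K\cap\{\eta\ne0\})\ge c_*|K|/2 .
\end{equation}
Indeed, $\eta$ is within $Ch^s\le Cu/C_2$ of its Taylor polynomial on $K$. By \eqref{eq:sublevel}, its zeros fill an arbitrarily small fraction of $K$, and the density is bounded.

We first bound the total of $\pr(B)$. The part where $\eta\ne0$ is $O(w^\gamma)$ by C3. Let $x\in\mbX$ be a zero of $\eta$ in a steep cube. By continuity, there is $r\in(0,2h]$ with $\sup_{K(x,r)}|\eta|=u/2$. By C1, \eqref{eq:nonzero} applies to $K(x,r)$. The Vitali covering lemma gives disjoint cubes $K_i$ of this form whose fivefold dilations cover all such zeros. These zeros thus have probability at most
\[
C\sum_i|K_i|\le C\,\pr(0<|\eta|\le u/2)\le Cw^\gamma .
\]

It remains to count cells. If a steep cube contains a retained cell, then $|\eta|\le Ch^{s'}$ on $Q^*$ by C2 and \eqref{eq:smooth}. Applying \eqref{eq:nonzero} to $Q^*$ and then C3 shows that there are $O(h^{s'\gamma-d})$ such cubes. The terms $\Lambda/m$ in \eqref{eq:steep} therefore sum to at most $N^C\sigma^2h^{s'\gamma}$. If $(s-1)\gamma\le2s$, then $2s+s'\gamma\ge s\gamma$, so $\sigma^2h^{s'\gamma}=O(w^\gamma)$. This proves \eqref{eq:steep}.
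\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:ci} and of the upper bounds in Theorem \ref{thm:minimax}}

\begin{proof}
Suppose that a statistic $T'$ has mean at most $F$ and variance at most $V'$, where $V'\ge1/m$. For $c\ge1$, Chebyshev's inequality and the inequality $(x-t)_+\le x^2/(4t)$ give
\[
\pr(T'-cV'\sqrt m>F)\le1/c,\qquad\E(T'-cV'\sqrt m-F)_+\le1/(c\sqrt m).
\]
Apply this conditionally to each candidate in $\underline F$, using Proposition \ref{prop:variance}. The values of $1/c$ sum to at most $2\alpha/9$. For every law we conclude that
\[
\pr(\underline F>F)\le\alpha/3,\qquad\E(\underline F-F)_+\le m^{-1/2}.
\]
Also $\pr(|\bar Z-\E\eta_L|>z_m)\le\alpha/3$. Part (i) now follows from \eqref{eq:LU}.

For part (ii), it remains to show that $\E(F-\underline F)_+=O(\rho_n)$. Recall that $m\asymp n$. In case (a), use the tuning vector of Proposition \ref{prop:bias} with $\epsilon<1/2-s(1+\gamma)/(2s+d)$. Then
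\[
\E(F-\underline F)_+\le C\big(\delta_m^{1+\gamma}+\sqrt V+M^5V\sqrt m+1/m\big)=O(\rho_n).
\]
In cases (b) and (c), choose $s_i\le s$ with $2s_i\gamma\ge d$. Condition C2 holds for $s_i$ with a larger constant, so \eqref{eq:at} gives $\E(F-\underline F)_+=O(m^{-1/2})$.

Now consider Theorem \ref{thm:minimax}. If $2s\gamma\ge d$, use $\widehat L$ and $\widehat U$ with $s$ included in $\cS$. If $2s\gamma<d$, estimate $F$ by $T^\circ$ clipped to $[0,1]$, with the tuning vector above. Its expected error is $O(\rho_n)$ by Propositions \ref{prop:variance} and \ref{prop:bias}, with no restriction on $(s-1)\gamma$. Substitute it and $\bar Z$ in \eqref{eq:LU}. By Markov's inequality, shifting these estimators by $C\rho_n/\alpha$ gives confidence limits that are valid over the class.
\end{proof}

\subsection*{A2. Proofs of the Lower Bounds}

We use a design like that of \citet{at}. Let $1/h$ be an integer and divide the unit cube into cubes $Q$ of side $h$. Let $X$ be uniform on the union of their concentric subcubes of side $h/2$. Let $\varphi_Q$ be rescaled copies of one smooth $[0,1]$-valued function, supported inside $Q$ and equal to $1$ on the subcube. For a set $\mathcal W$ of $W$ cubes, put
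\[
\eta=\sum_{Q\in\mathcal W}\vartheta_Q\varphi_Q,\qquad|\vartheta_Q|\le h^s .
\]
Then C1 and C2 hold for large $C_0$.

For $L$, take $\mu_0=1-\mu_1=(1+\eta)/2$, so that $L=h^d\sum_Q(\vartheta_Q)_+$. For $U$, take $\mu_0=\mu_1=(1+\eta)/2$, so that $U=(1-h^d\sum_Q|\vartheta_Q|)/2$. In both cases the trial is equivalent to $n$ i.i.d. pairs $(X_i,Z_i)$ with regression function $\eta$.

\medskip
\noindent{\bf Proof of the lower bounds in Theorem \ref{thm:minimax}}

\begin{proof}
\emph{Step 1: two priors.} Let $D=\lceil2\log n\rceil$ and $\mathcal Y=\{0,1/4,1^2,2^2,\dots,D^2\}$. The divided difference weights $\omega_y=\prod_{y'\in\mathcal Y\setminus\{y\}}(y-y')^{-1}$ annihilate polynomials of degree at most $D$. Direct calculation and Wallis' product give
\[
|\omega_0|=\frac4{D!^2},\qquad|\omega_{1/4}|\le\frac{2\pi}{D!^2},\qquad|\omega_{j^2}|=\frac{2}{(D-j)!\,(D+j)!\,(j^2-1/4)}\quad(j\ge1).
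\]
Hence $\sum_y|\omega_y|\le15/D!^2$. Next use $\sqrt y=\frac2\pi\int_0^\infty\{1-t^2/(y+t^2)\}\,dt$ and $\sum_y\omega_y/(y+t^2)=(-1)^{D+1}/\prod_y(y+t^2)$. These give
\[
\Big|\sum_y\omega_y\sqrt y\Big|=\frac2\pi\int_0^\infty\frac{dt}{(t^2+1/4)\prod_{j=1}^D(j^2+t^2)}\ge\frac{2}{5\pi D!^2},
\]
where we restricted the integral to $[0,1]$ and used $\prod_j(1+j^{-2})<4$.

Normalize the positive and negative parts of $\omega$, and map $y$ to $\pm\sqrt y$ with a fair sign. This gives two symmetric laws on $\{0\}\cup\{1/2\le|x|\le D\}$. Their moments agree up to order $2D$, and their absolute first moments differ by at least an absolute constant.

\emph{Step 2: the case $2s\gamma<d$.} Let $1/h$ be the least integer with $nh^{2s+d}\le D/4$. Put $\delta=h^s/D\asymp\delta_n$ and $W=\lfloor\delta^\gamma h^{-d}\rfloor$. Then $W$ grows as a power of $n$. Draw the $\vartheta_Q/\delta$ independently from one of the two laws. The event $\eta(X)\neq0$ has probability at most $\delta^\gamma$, and on it $|\eta(X)|\ge\delta/2$. So C3 holds.

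The two prior means of $L$ differ by at least $cWh^d\delta\asymp\delta_n^{1+\gamma}$. The prior standard deviations are at most $\sqrt Wh^dD\delta$, which is of smaller order. Hence there are $L_0$ and $\Gamma\asymp\delta_n^{1+\gamma}$ such that, with probability tending to one, $L\le L_0$ under one prior and $L\ge L_0+\Gamma$ under the other.

Condition on the covariates, and let $n_Q$ be the number in $Q$. The likelihood of the responses in $Q$ relative to fair signs is $\prod_i\{1+\vartheta_Q\varphi_Q(X_i)Z_i\}$. Products of distinct fair signs are orthonormal. The squared $L_2$ distance between the two mixed likelihoods is therefore at most $4\sum_{l>2D}\binom{n_Q}{l}h^{2sl}$. Its expectation is at most
\begin{equation}\label{eq:chi}
4\sum_{l>2D}\frac{(nh^{2s+d})^l}{l!}\le4\sum_{l>2D}(e/8)^l\le4e^{-2D}.
\end{equation}
Summing over cubes, the total variation distance between the two mixtures is at most $We^{-D}\to0$.

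The event $\{\widetilde L\le L_0+\Gamma/2\}$ thus has almost the same probability under both mixtures. Any estimator therefore errs by at least $\Gamma/2$ with probability at least $1/2-o(1)$ under one of them. A valid lower limit satisfies $\widetilde L\le L_0$ with probability at least $1-\alpha-o(1)$ under the first mixture, and hence under the second. Its expected shortfall there is at least $(1-\alpha-o(1))\Gamma$. The argument for $U$ is the same.

If $\gamma=0$, we may instead take $X$ uniform on the whole cube. This only multiplies the sums defining $L$ and $U$ by a constant in $[2^{-d},1]$.

\emph{Step 3: the term $n^{-1/2}$.} Take $X$ uniform, and compare $\eta\equiv1/2$ with $\eta\equiv1/2+cn^{-1/2}$. Both bounds change by order $n^{-1/2}$. For small $c$ the total variation distance is at most $(1-\alpha)/2$, and the preceding testing argument applies.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:partition}}

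\begin{proof}
Let $1/h$ be the least integer with $nh^{2s+d}\le1/6$, and let $W=\lfloor h^{s\gamma-d}\rfloor$. Take $\vartheta_Q=\pm h^s$ with independent fair signs. Then C3 holds. The signs remain independent given the data. Let $\beta_Q$ be the smaller posterior probability of the sign in $Q$. Changing one sign costs Kullback--Leibler divergence at most $3nh^{2s+d}\le1/2$, so $\E\beta_Q\ge1/4$ by Pinsker's inequality.

For a fixed $[0,1]$-valued $\chi$, we have $L-\int\chi\eta\,d\pr=h^{s+d}\sum_Q\ell_Q$. Here $\ell_Q$ is the conditional mean on $Q$ of $1-\chi$ if $\vartheta_Q>0$, and of $\chi$ otherwise. Under the posterior, the $\ell_Q\in[0,1]$ are independent with means at least $\beta_Q$.

If $\Delta$ has at most $W/25$ cells, then $L(\theta,\Delta)$ is the maximum of $\int\chi\eta\,d\pr$ over at most $2^{W/25}$ indicators of unions of cells. Hoeffding's maximal inequality gives
\[
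\E\{L-L(\theta,\Delta)\}\ge h^{s+d}W\Big(\frac14-\sqrt{\frac{\log2}{50}}\Big)\ge\frac{h^{s+d}W}8\asymp n^{-s(1+\gamma)/(2s+d)} .
\]
The same calculation covers a single learned $\chi$.

Finally, a dual bound integrates, at each $x$, an affine minorant of $(\mu_0-\mu_1)_+$. On our family this is an affine minorant of $\eta_+$ on $[-1,1]$. It is at most $\chi(x)\eta$, where $\chi(x)$ is its slope clipped to $[0,1]$.
\end{proof}

\subsection*{A3. The White Noise Model}

\noindent{\bf Proof of Theorem \ref{thm:wn}}

\begin{proof}
For the lower bound, use the priors of Appendix A2 with $\gamma=0$, scaled by a constant at most $1$ so that C2 holds. The likelihood ratios in $Q$ for coefficients $\vartheta$ and $\vartheta'$, relative to pure noise, have inner product $\exp(\vartheta\vartheta'n\int\varphi_Q^2)$. Expanding the exponential bounds the squared distance between the mixtures by \eqref{eq:chi}. The rest of the argument is unchanged.

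For the upper bound, add independent noise to obtain three independent copies $Y_0,Y_2,Y_3$ of the model with $m=n/3$. Let both $\pr$ and $\hP$ be Lebesgue measure on $[0,1]^d$. Use the tuning vector of Proposition \ref{prop:bias} with $\gamma=0$, and retain every cell. Let $g_Q$ be the least squares polynomial computed from $Y_0$ on $Q^*\cap[0,1]^d$, without thresholding. Step 1 of that proof applies with Gaussian tail bounds and gives \eqref{eq:smooth}.

Put $\phi_j=1_{R_j^*}/\pr(R_j^*)$, so that $a_j=\int\phi_j(\eta-g_Q)$ and $v(\phi_j)\le b^jw^2/\Lambda$. For complex $\psi$, the statistic
\[
\exp\Big\{\int\psi\,(dY_2-g_Q\,dx)-\frac1{2m}\int\psi^2\Big\}
\]
has mean $\exp\int\psi(\eta-g_Q)$ and second absolute moment $\exp\{2\operatorname{Re}\int\psi(\eta-g_Q)+v(\psi)\}$. These are the identities \eqref{eq:poisson}. Using this statistic with $\psi=i\nu\psi_\zeta/w$ in place of the product in $\hat q_B$, we obtain \eqref{eq:qhat} by the same proof.

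Set $\hat y_B=\int_BdY_3$, which has norm at most $3wh^d$, and let
\[
T^\circ=\int_{G^c}\sgn(g)\,dY_3+\sum_B\hat y_B\hat q_B .
\]
Outside an event of probability $O(1/n)$ determined by $Y_0$, Step 3 of Proposition \ref{prop:variance} bounds the conditional variance by $V\le m^{-1+\epsilon}$, and Step 3 of Proposition \ref{prop:bias} bounds the conditional bias by $C\delta_n$. For small $\epsilon$, the estimator $T^\circ$ clipped to $[0,C_0]$ has risk $O(\delta_n)$.
\end{proof}

\end{document}
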